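\documentclass[12pt]{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hb}{\mathcal{H}_{\mathrm b}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{Controllability of atoms and molecules\\ via weak and quasi-static fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
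\maketitle

\begin{abstract}
We prove that the bound states of every atom and every molecule, described by the full non-relativistic Coulomb Hamiltonian of its electrons and nuclei, can be controlled by a spatially uniform electric field. Up to a global phase, one can approximate every unitary transformation of the space of bound states that commutes with the permutations of identical particles. The field can be taken arbitrarily weak, and two of its three components arbitrarily slow. No genericity or non-resonance assumption is made. The result follows from a controllability criterion for bilinear quantum systems that allows arbitrary continuous spectrum and embedded eigenvalues. Enantio-selective excitation is obtained as a consequence.
\end{abstract}

\section{Introduction}

Let a closed quantum system be governed by the bilinear Schr\"odinger equation
\begin{equation}\label{system}
 i\dot\psi=H(u)\psi=\Big(H_0+\sum_{\ell=1}^m u_\ell H_\ell\Big)\psi ,
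\end{equation}
with drift $H_0$, coupling operators $H_1,\dots,H_m$ and real controls $u_1,\dots,u_m$. The example behind much of the theory is a molecule in a laser field. There $H_0$ is the Coulomb Hamiltonian of the electrons and the nuclei, and the controls describe the three components of a uniform electric field. The basic question is whether such a field can take the molecule from any superposition of bound states to any other one allowed by symmetry.

The available answers concern models of the molecule, such as finitely many levels \cite{Ramakrishna} or a rigid rotor \cite{BPS,Leibscher2022}. The Coulomb Hamiltonian itself presents three difficulties. Its eigenvalues are degenerate and, beyond two particles, not explicitly known, so that non-resonance and coupling conditions cannot be checked. It has continuous spectrum, so that a field driving one transition also ionizes or dissociates other states. Finally, it may have eigenvalues embedded in the continuum, and these may be resonant with the transition that one wants to drive.

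Liang, Pozzoli, Leibscher, Sigalotti, Koch and Boscain \cite{LPLSKB} showed that, for systems with discrete spectrum and suitable eigenvalue intersections, a static field removes the resonances and creates the missing couplings. One time-dependent control is then enough. The present paper starts from this idea, with the static field replaced by a weak \emph{quasi-static} one, that is, by a field containing only arbitrarily low frequencies.

Our main result is that \eqref{system} is controllable on its bound states as soon as it is \emph{observable}, in the sense that mixtures of superpositions of eigenstates can be told apart by measuring $H_m$ after suitable controls. Nothing is assumed about the spectrum of $H_0$. The controls that we obtain are arbitrarily weak, and all of them except $u_m$ are quasi-static. Observability, on the other hand, may be checked with controls of any strength and speed, and it does not matter if they destroy the molecule. This makes it possible to verify the condition for the Coulomb Hamiltonian without any information on its eigenvalues. We conclude that \emph{every atom and every molecule is approximately controllable on its bound states, the only obstruction being the permutation symmetry of identical particles.} We are not aware of an earlier result of this kind for any atom with more than one electron or for any molecule.

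The proof combines two facts. A slow field does not ionize a bound state, up to any prescribed order of perturbation theory, so that its small effects can be accumulated by repetition. At the same time, by causality, the response to slow fields determines the response to all fields. The argument uses compactness and gives no estimate of the control time.

Section~\ref{s-ass} contains the assumptions. In Section~\ref{s-prev} we define controllability on bound states and compare it with previous results. The general criterion (Theorem~\ref{thm:main}) is stated and proved in Section~\ref{s-main}. It is applied to atoms and molecules in Section~\ref{s-mol} (Theorem~\ref{thm:molecule}) and to enantio-selective excitation in Section~\ref{s-enantio}.

\section{Assumptions}\label{s-ass}

We say that System~\eqref{system} satisfies \textbf{(A)} if
\begin{itemize}
\item $\HH$ is a separable complex Hilbert space and $H_0$ is self-adjoint on $\HH$; its domain $\DD$ carries the graph norm;
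\item $H_1,\dots,H_m$ ($m\ge1$) are symmetric on $\DD$ and Kato-small: for each $a>0$ there is $b\geq 0$ with $\|H_\ell\psi\|\le a\|H_0\psi\|+b\|\psi\|$ on $\DD$;
\item $\Gamma$ is a finite, possibly trivial, group of unitary operators that preserve $\DD$ and commute with $H_0,\dots,H_m$.
\end{itemize}
In contrast with \cite{LPLSKB}, the resolvent of $H_0$ need not be compact. We write $\Pi_\lambda$ for the eigenprojection of an eigenvalue $\lambda$ of $H_0$, $\Pi=\sum_\lambda\Pi_\lambda$, and $\DD_0$ for the space of finite linear combinations of eigenvectors. Embedded eigenvalues and infinite multiplicities are included here. Scalar products are linear in the second argument.

\begin{definition}[Bound states]
A \emph{level projection} is the eigenprojection of an isolated eigenvalue of finite multiplicity of the restriction of $H_0$ to an isotypic component of $\Gamma$. The \emph{space of bound states} $\Hb$ is the closed span of the ranges of the level projections.
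\end{definition}

Each isotypic component is treated separately because a bound state of a many-electron system may lie in the continuum of another symmetry type.

\begin{definition}[Observability]\label{def:obs}
System~\eqref{system} is \emph{observable} if $F=0$ is the only self-adjoint finite-rank operator, commuting with $\Gamma$ and with range in $\DD_0$, such that
\begin{equation}\label{eq:unobs}
\tr\big(H_m\,UFU^*\big)=0
\end{equation}
for the propagator $U$ of every piecewise constant control $u:[0,T]\to\R^m$, $T\ge0$.
\end{definition}

We shall use the following standard facts. If $u:\R\to\R^m$ is piecewise $C^1$ and of bounded variation, then \eqref{system} has a unitary propagator $U_u(t,s)$, which preserves $\DD$ \cite{Kato53}. For $\psi\in\DD$,
\begin{equation}\label{eq:kato}
\|U_u(t,s)\psi\|_\DD\le C\|\psi\|_\DD,\qquad
\|(U_u(t,s)-U_{u'}(t,s))\psi\|\le C\|u-u'\|_{L^1(s,t)}\|\psi\|_\DD ,
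\end{equation}
where $C$ depends only on a bound for the supremum and the total variation of the controls. Hence, if $u$ is also integrable, the strong limits
\[
\Omega_u(t)=\lim_{s\to-\infty}U_u(t,s)e^{-isH_0},\qquad S_u=\lim_{t\to+\infty}e^{itH_0}\Omega_u(t)
\]
exist. They are isometries, commute with $\Gamma$, and satisfy the estimates \eqref{eq:kato}. Moreover,
\begin{equation}\label{eq:shift}
\Omega_{u(\cdot-\tau)}(t+\tau)=\Omega_u(t)e^{-i\tau H_0},\qquad S_{u(\cdot-\tau)}=e^{i\tau H_0}S_ue^{-i\tau H_0}.
\end{equation}

Finally, there is a sequence $t_n\to+\infty$ such that
\begin{equation}\label{eq:rec}
e^{-it_nH_0}\to\Pi\quad\text{weakly, and hence strongly on }\Pi\HH .
\end{equation}
Indeed, finitely many phases $e^{-it\lambda}$ are close to $1$ on a set of times of positive lower density. By Wiener's theorem, finitely many matrix elements of $e^{-itH_0}(1-\Pi)$ are close to $0$ on a set of density one. A diagonal argument gives \eqref{eq:rec}.

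\section{Controllability on bound states: previous results}\label{s-prev}

Let $\Sch$ be the space of Schwartz functions on $\R$, with values in $\R$ or $\R^m$ according to the context. We set $\hat v(\omega)=\int e^{i\omega t}v(t)\,dt$ and denote by $\Sch_\kappa$ the space of all $v\in\Sch$ with $\hat v$ supported in $[-\kappa,\kappa]$. Given $\eta>0$, a control $u\in\Sch$ is \emph{$\eta$-admissible} if
\[
\sup_{t\in\R}\big(|u(t)|+|\dot u(t)|\big)<\eta\qquad\text{and}\qquad u_1,\dots,u_{m-1}\in\Sch_\eta .
\]

\begin{definition}[Approximate controllability on bound states]\label{def:contr}
System~\eqref{system} is \emph{approximately controllable on its bound states} if the following holds. For every unitary operator $\Upsilon$ of $\Hb$ commuting with $\Gamma$, all $\psi_1,\dots,\psi_k\in\Hb$ and all $\delta,\eta>0$, there is an $\eta$-admissible control $u$ such that
\[
\|U_u(T,-T)\psi_j-\Upsilon\psi_j\|<\delta,\qquad j=1,\dots,k,
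\]
for arbitrarily large values of $T$.
\end{definition}

\begin{remark}
Commutation with $\Gamma$ is necessary, since all propagators have this property. If one gives up the constraint on frequencies, then by \eqref{eq:kato} the control can be replaced by a small piecewise constant one. For trivial $\Gamma$ and compact resolvent, Definition~\ref{def:contr} therefore implies approximate controllability on the unitary group in the sense of \cite{BCCS,LPLSKB}.
\end{remark}

When $H_0$ has a basis of eigenvectors, approximate controllability is known under non-resonance and coupling conditions, or under conditions on Lie algebras built from the spectral data \cite{CMSB,Nersesyan,BCCS,BCS,Keyl}. Eigenvalue intersections give one way of checking them \cite{BGRS}. The result with a static field mentioned in the introduction reads as follows; we refer to \cite{LPLSKB} for the terminology.

\begin{theorem}[Theorem 4.1 in \cite{LPLSKB}]\label{thm:static}
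Let $m=2$, let $H_0$ be bounded below with compact resolvent, and let $H_1,H_2$ be Kato-small. Suppose that $H(\cdot)$ has a weakly conically connected spectrum, with rationally unrelated germs at all intersections. Then almost every constant value of $u_1$ yields a single-input system that is approximately controllable on the unitary group.
\end{theorem}

In the presence of continuous spectrum, the closest results known to us are those of Mirrahimi \cite{Mirrahimi} and of Boussa\"id, Caponigro and Chambrion \cite{BCC}. The former approximately stabilizes the bound states of one particle in a decaying potential, under non-resonance and coupling assumptions. The latter treat the bound states of the Morse oscillator. A different method, which does not use the spectrum, gives small-time controllability on the whole unit sphere \cite{DN,BP,Pozzoli}. It requires large controls, and coupling potentials beyond those of a uniform field.

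None of these controllability theorems is used below. In Section~\ref{s-mol} we borrow a limit formula from \cite{DN}.

\section{Main result}\label{s-main}

\begin{theorem}\label{thm:main}
Assume that System~\eqref{system} satisfies \textbf{\upshape(A)} and is observable. Then it is approximately controllable on its bound states.
\end{theorem}

The proof has the following parts.
\begin{itemize}
\item Lemma~\ref{lem:expansion} expands the dynamics in powers of the control and shows that slow controls cause no leakage from a bound level, to high order.
\item Lemma~\ref{lem:causality} shows that an operator $F$ whose response to slow controls vanishes at every order satisfies \eqref{eq:unobs}.
\item Lemmas~\ref{lem:semigroup} and~\ref{lem:amplify} describe what can be achieved by repeating pulses. In particular, effects of any order can be amplified to one-parameter groups.
\item We then apply observability twice: first to decouple finitely many bound levels from all other eigenstates, and then to generate all unitary transformations of these levels.
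\end{itemize}

For $v\in\R^m$ we write $v\cdot H=\sum_{\ell=1}^m v_\ell H_\ell$. Given $v\in\Sch$ and $\phi\in\DD_0$, set $\psi_0(t)=e^{-itH_0}\phi$ and, for $k\ge1$,
\begin{equation}\label{eq:dyson}
g_k(t)=(v(t)\cdot H)\,\psi_{k-1}(t),\qquad \psi_k(t)=-i\int_0^\infty e^{-isH_0}g_k(t-s)\,ds .
\end{equation}
If $\psi_{k-1}$ and its derivatives are bounded in $\DD$, then $g_k$ is an $\HH$-valued Schwartz function. So $\psi_k$ and its derivatives are bounded in $\HH$, and the identity $H_0\psi_k=i\dot\psi_k-g_k$ shows that they are bounded in $\DD$. The recursion is therefore well defined. Using a different function $v$ at each step, we see that $\psi_k$ and $g_k$ come from continuous $k$-linear maps on $\Sch$. For $\phi$ in a fixed eigenspace, all bounds are proportional to $\|\phi\|$. We write $\psi_k(t)=\Psi^v_k(t)\phi$.

Let $F=\sum_r f_r|\phi_r\rangle\langle\phi_r|$ be a finite sum with $f_r\in\R$ and $\phi_r\in\DD_0$. Its \emph{response} to a control $u$, and its response of order $k$ to $v\in\Sch$, are
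\[
y_u(t)=\sum_rf_r\langle\Omega_u(t)\phi_r,H_m\Omega_u(t)\phi_r\rangle,\qquad
y^v_k(t)=\sum_rf_r\sum_{j+l=k}\langle\Psi^v_j(t)\phi_r,H_m\Psi^v_l(t)\phi_r\rangle .
\]

\begin{lemma}\label{lem:expansion}
Let $M\ge1$ be an integer, and let $u(\eps)$ be a polynomial in $\eps$ with coefficients in $\Sch$ and no constant term.
\begin{enumerate}
\item[(i)] For every eigenvalue $\lambda$, the operator $S_{u(\eps)}\Pi_\lambda$ has a Taylor expansion in norm at $\eps=0$, to every order.
\item[(ii)] For every level projection $P_0$ there is $\kappa>0$, depending only on $P_0$ and $M$, such that $(1-P_0)S_{u(\eps)}P_0=O(\eps^{2M})$ if the coefficients of $u(\eps)$ are in $\Sch_\kappa$.
\item[(iii)] For $v\in\Sch$ we have $y_{\eps v}=\sum_{k<M}\eps^ky_k^v+O(\eps^M)$, uniformly on $\R$. If $F$ commutes with $H_0$ and $v\in\Sch_\kappa$, then the Fourier transform of $y^v_k$ is supported in $[-k\kappa,k\kappa]$.
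\end{enumerate}
\end{lemma}

\begin{proof}
The sum $\psi_0+\dots+\psi_n$ solves \eqref{system} with control $v$ up to the source term $-g_{n+1}$, and its difference with $\Omega_v(t)\phi$ tends to zero as $t\to-\infty$. Hence
\begin{equation}\label{eq:remainder}
\begin{aligned}
\Big\|\Omega_v(t)\phi-\sum_{k=0}^n\psi_k(t)\Big\|&\le\|g_{n+1}\|_{L^1},\\
\Big\|S_v\phi-\phi+i\sum_{k=1}^n\int_\R e^{isH_0}g_k(s)\,ds\Big\|&\le\|g_{n+1}\|_{L^1}.
\end{aligned}
\end{equation}
For $v=u(\eps)$, the function $g_k$ is a polynomial in $\eps$ divisible by $\eps^k$. This proves (i). The expansion in (iii) follows from \eqref{eq:kato}, \eqref{eq:remainder} and the inequality
\begin{equation}\label{eq:output}
|\langle\psi,H_m\psi\rangle-\langle\psi',H_m\psi'\rangle|\le\|\psi-\psi'\|\,\big(\|H_m\psi\|+\|H_m\psi'\|\big).
\end{equation}

Now let $H_0\phi=\lambda\phi$ and $v\in\Sch_\kappa$. The map $g_k\mapsto\psi_k$ commutes with convolutions, so it does not enlarge the support of the Fourier transform. By induction, $\hat g_k$ and $\hat\psi_k$ are supported in $I_k=[\lambda-k\kappa,\lambda+k\kappa]$. If $F$ commutes with $H_0$, the $\phi_r$ can be chosen to be eigenvectors, and the second part of (iii) follows.

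If $h$ is a complex Schwartz function with $\hat h=0$ on $I_k$, then
\[
\hat h(H_0)\int e^{isH_0}g_k(s)\,ds=\int e^{isH_0}(h*g_k)(s)\,ds=0 .
\]
So $\int e^{isH_0}g_k(s)\,ds$ lies in the spectral subspace of $H_0$ for $I_k$. For $\phi\in P_0\HH$ it also lies in the isotypic component of $\phi$. Choose $2M\kappa$ smaller than the distance from $\lambda$ to the rest of the spectrum in this component. Then these integrals belong to $P_0\HH$ for $k\le 2M$, and \eqref{eq:remainder} gives (ii).
\end{proof}

We call $F$ \emph{silent} if for every $k\ge0$ there is $\kappa>0$ such that $y^v_k\equiv0$ for all $v\in\Sch_\kappa$. The next lemma rests on the principle behind the Kramers--Kronig relations.

\begin{lemma}\label{lem:causality}
If $F$ is silent, then it satisfies \eqref{eq:unobs} for every piecewise constant control.
\end{lemma}

\begin{proof}
We first show that $y^v_k(0)=0$ for all $v\in\Sch$. This is clear for $k=0$. For $k\geq1$, write $y_k^v(0)=Y(v,\dots,v)$ with $Y$ a continuous symmetric $k$-linear form. By polarization, $Y$ vanishes on $(\Sch_\kappa)^k$. By \eqref{eq:dyson}, as a function of any one of its arguments, $Y$ is a tempered distribution supported in $(-\infty,0]$. The Fourier transform of such a distribution is the boundary value of a function holomorphic in a half-plane, so it cannot vanish on an interval unless it is zero \cite[Theorem~3.1.15 and Section~7.4]{Hormander}. Applying this to one argument after another gives $Y=0$.

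Next we sum the expansion for a special class of controls. Let $v\in\Sch$ satisfy
\begin{equation}\label{eq:exppoly}
v(t)=\sum_{j=1}^d c_je^{jt}\quad\text{for }t\le0,\qquad c_j\in\R^m,
\end{equation}
and let $H_0\phi=\lambda\phi$. Put $R_n=(\lambda+in-H_0)^{-1}$. For $t\le0$ and $k\ge1$, recursion \eqref{eq:dyson} gives finite sums
\[
g_k(t)=\sum_{n\ge k}e^{(n-i\lambda)t}g_{k,n},\qquad \psi_k(t)=\sum_{n\ge k}e^{(n-i\lambda)t}R_ng_{k,n},
\]
whose coefficients satisfy
\[
\sum_n\|g_{k+1,n}\|\le\beta_k\sum_n\|g_{k,n}\|,\qquad \beta_k=\sup_{n\ge k}\sum_{j=1}^d\|(c_j\cdot H)R_n\| .
\]
The operators $R_n:\HH\to\DD$, $n\ge1$, are uniformly bounded, and $\beta_k\to0$ by Kato-smallness. Thus $\sum_k\psi_k$ converges absolutely in $\DD$, uniformly for $t\le0$, whatever the size of the $c_j$. By \eqref{eq:remainder}, in which only the $L^1$ norm on $(-\infty,t]$ is needed for the first inequality, the sum is $\Omega_v(t)\phi$. Therefore $y_v(0)=\sum_ky^v_k(0)=0$.

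Let $u$ be piecewise constant and supported in $[-T,0]$. Smooth it, and then approximate it in $C^1([0,1])$ by polynomials in the variable $e^t$. This shows that $u$ is the limit in $L^1(-\infty,0)$ of functions \eqref{eq:exppoly} with uniformly bounded variation on $(-\infty,0]$. By \eqref{eq:kato} and \eqref{eq:output}, $y_u(0)=0$.

By \eqref{eq:shift}, the operator $e^{-iTH_0}Fe^{iTH_0}$ is silent too, so the same conclusion holds for it. Since $\Omega_u(0)=U_u(0,-T)e^{iTH_0}$, this is \eqref{eq:unobs}.
\end{proof}

From now on we fix $\eta>0$. Let $\CC$ be the convex hull, closed in the weak operator topology, of the operators $\Pi S_u\Pi$ on $\Pi\HH$, with $u$ $\eta$-admissible. It is a weakly compact set of contractions commuting with $\Gamma$, and it contains the identity. By \eqref{eq:shift} it is invariant under conjugation by $e^{itH_0}$.

\begin{lemma}\label{lem:semigroup}
The set $\CC$ is a semigroup. Let $P$ be a finite sum of distinct level projections, and let $Q\ge P$ be the orthogonal projection onto the vectors that are fixed by every $c\in\CC$ with $cP=P$. Then $Q\in\CC$, and $Q$ commutes with $H_0$.
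\end{lemma}

\begin{proof}
If $u,u'$ are $\eta$-admissible, so is $u+u'(\cdot-\tau)$ for large $\tau$. Moreover,
\[
S_{u+u'(\cdot-\tau)}-e^{i\tau H_0}S_{u'}e^{-i\tau H_0}S_u\to0\quad\text{strongly as }\tau\to+\infty .
\]
Indeed, the difference vanishes for large $\tau$ when $u,u'$ have compact support, and the general case follows from \eqref{eq:kato}. Taking $\tau=t_n$ and using \eqref{eq:rec}, we get $\Pi S_{u'}\Pi S_u\Pi\in\CC$. Multiplication is bilinear and separately weakly continuous, so $\CC$ is a semigroup.

The set $\CC_P=\{c\in\CC\mid cP=P\}$ is a weakly closed convex semigroup. That it contains $Q$ is the ergodic theorem of Alaoglu and Birkhoff \cite{AB}, whose proof we recall. For $c\in\CC_P$, the Ces\`aro means of the powers of $c$ converge strongly to the orthogonal projection onto $\ker(1-c)$, which therefore belongs to $\CC_P$. By strict convexity of the norm, the fixed vectors of $(c_1+\dots+c_n)/n$ are the common fixed vectors of $c_1,\dots,c_n$. These projections thus form a decreasing net, with strong limit $Q$. Finally, $\CC_P$ is invariant under conjugation by $e^{itH_0}$, and hence so is $Q$.
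\end{proof}

Inserting $Q$ between pulses has the effect of the repeated measurements in the quantum Zeno effect \cite{MS}, although no measurement is made. The following lemma describes what can be accumulated in this way.

\begin{lemma}\label{lem:amplify}
Let $\mathcal B$ be a norm-closed semigroup of contractions of a Hilbert space $\mathcal K$, containing the identity, and let $P$ be an orthogonal projection of finite rank. Assume that
\[
\mathcal G=\{b\in\mathcal B\mid b\text{ restricts to a unitary operator of }P\mathcal K\}
\]
is a group. Then $\g=\{X\text{ bounded}\mid e^{sX}\in\mathcal G\text{ for all }s\in\R\}$ is a real vector space of skew-adjoint operators.

Let $b_0(\eps),b_1(\eps)\in\mathcal B$, defined for small $\eps\ge0$, have Taylor expansions in norm to every order, with $b_0(0)=b_1(0)=1$ and $b_1-b_0=O(\eps^M)$. Assume that their restrictions to $P\mathcal K$ are at distance $O(\eps^{2M})$ from the unitary group of $P\mathcal K$. Then
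\[
b_j^*b_j=1+O(\eps^{2M})\quad(j=0,1),\qquad \dist(b_0^*b_1-1,\g)=O(\eps^{2M}).
\]
\end{lemma}

\begin{proof}
The elements of $\mathcal G$ are contractions with contractive inverses, so they are unitary. The group $\mathcal G$ is norm-closed. By the Lie product formula, $\g$ is a closed real vector space. It is invariant under conjugation by $\mathcal G$.

Let $b$ be $b_0$ or $b_1$. We claim that, for $1\le k\le2M$, there is a polynomial $Z(\eps)$ with coefficients in $\g$ such that $Z(0)=0$ and $e^{-Z(\eps)}b(\eps)=1+O(\eps^k)$. For $k=1$ take $Z=0$. Suppose that the claim holds for some $k<2M$, and write
\[
e^{-Z(\eps)}b(\eps)=1+\eps^kX+O(\eps^{k+1}).
\]
The left-hand side is in $\mathcal B$. Raising it to the power $\lfloor s\eps^{-k}\rfloor$ and letting $\eps\to0$, we get $e^{sX}\in\mathcal B$ for $s\ge0$. The restriction of the left-hand side to $P\mathcal K$ is at distance $O(\eps^{2M})$ from the unitary group of $P\mathcal K$. Since $k<2M$, it follows that $X$ preserves $P\mathcal K$ and is skew-adjoint on it. So $e^{sX}\in\mathcal G$ for $s\geq0$, and $X\in\g$ because $\mathcal G$ is a group. Replacing $Z$ by $Z+\eps^kX$ proves the claim for $k+1$.

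Thus $b_j=e^{Z_j}+O(\eps^{2M})$ with $Z_j\in\g$ tending to zero, which gives the first estimate. The logarithm is Lipschitz near the identity, so $Z_1-Z_0=O(\eps^M)$. Consequently
\[
b_0^*b_1=1+\int_0^1e^{-sZ_0}(Z_1-Z_0)e^{sZ_0}\,ds+O(\eps^{2M}),
\]
and the integral belongs to $\g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a finite sum $P$ of distinct level projections, and let $Q$ be as in Lemma~\ref{lem:semigroup}. For each $M\geq1$, choose $\kappa_M\in(0,\eta]$ such that Lemma~\ref{lem:expansion}(ii) holds for all the level projections in $P$.

\emph{Step 1: a slow field and a much weaker probe.} Let $v\in\Sch_{\kappa_M}$ be $\R^m$-valued and let $w\in\Sch$ be scalar. For small $\eps$, the controls
\[
u^0=\eps v,\qquad u^1=\eps v+\eps^M(0,\dots,0,w)
\]
are $\eta$-admissible. Set $S_j=S_{u^j}$. Differentiating $\langle\Omega_{u^0}(t)\phi,\Omega_{u^1}(t)\phi\rangle$ in $t$, for $\phi\in\DD$, we obtain
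\[
\langle S_0\phi,S_1\phi\rangle-\|\phi\|^2=-i\eps^M\int w(t)\,\langle H_m\Omega_{u^0}(t)\phi,\Omega_{u^1}(t)\phi\rangle\,dt .
\]
By \eqref{eq:kato}, both $S_1-S_0$ and $\Omega_{u^1}(t)-\Omega_{u^0}(t)$ are $O(\eps^M)$ as operators from $\DD$ to $\HH$. Lemma~\ref{lem:expansion}(iii) then gives, for every self-adjoint finite-rank $F$ with range in $\DD_0$,
\begin{equation}\label{eq:variation}
\tr\big(F(S_0^*S_1-1)\big)=-i\sum_{k<M}\eps^{M+k}\int w(t)\,y^v_k(t)\,dt+O(\eps^{2M}).
\end{equation}
We shall also use that, for every orthogonal projection $R$ and $j,l\in\{0,1\}$,
\begin{equation}\label{eq:leak}
RS_j^*S_lR=(RS_jR)^*(RS_lR)+\big((1-R)S_jR\big)^*\big((1-R)S_lR\big).
\end{equation}

\emph{Step 2: $Q=P$.} Suppose otherwise. The projection $Q-P\le\Pi$ commutes with $H_0$, so its range contains an eigenvector $\chi$. Let $\Lambda$ be the finite set formed by the eigenvalue of $\chi$ and the eigenvalues on $P\HH$. Put $Q_\lambda=Q\Pi_\lambda$ and $\mathcal K=\bigoplus_{\lambda\in\Lambda}Q_\lambda\HH$. The norms of $\DD$ and $\HH$ are equivalent on $\mathcal K$.

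Let $\mathcal B$ be the set of restrictions to $\mathcal K$ of those $c\in\CC$ that commute with $Q$ and with every $\Pi_\lambda$. It is a weakly compact, hence norm-closed, semigroup. By the definition of $Q$, an element of $\mathcal B$ that is the identity on $P\HH$ is the identity on $\mathcal K$.

Define $\mathcal G$ and $\g$ as in Lemma~\ref{lem:amplify}. The restrictions to $P\HH$ of the elements of $\mathcal G$ form a closed subsemigroup of a compact group, and hence a group. So for each $b\in\mathcal G$ there is $b'\in\mathcal G$ with $bb'=b'b=1$ on $P\HH$, and therefore on $\mathcal K$. Thus $\mathcal G$ is a group, and the map $X\mapsto PXP$ is injective on $\g$.

Let $F_1=\sum_{\sigma\in\Gamma}|\sigma\chi\rangle\langle\sigma\chi|$. By this injectivity, there is $F_0\in iP\g P$ with $\tr(F_0X)=\tr(F_1X)$ for all $X\in\g$. The self-adjoint operator $F=F_1-F_0$ has finite rank and range in $\mathcal K\subset\DD_0$. It commutes with $\Gamma$ and $H_0$, and $\tr(FX)=0$ on $\g$. It is nonzero, since the ranges of $F_0$ and $F_1$ are orthogonal. We show that it is silent.

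Take $v\in\Sch_{\kappa_M/M}$ and $w\in\Sch_{\kappa_M}$ in Step~1, and set
\[
b_j=\sum_{\lambda\in\Lambda}Q_\lambda S_jQ_\lambda,\qquad j=0,1 .
\]
The time averages of $e^{itH_0}QS_jQe^{-itH_0}\in\CC$ converge weakly to the sum of $Q_\lambda S_jQ_\lambda$ over all eigenvalues $\lambda$. Hence $b_j\in\mathcal B$. By Step~1 and Lemma~\ref{lem:expansion}(i),(ii), the curves $b_0,b_1$ satisfy the hypotheses of Lemma~\ref{lem:amplify}. Its first estimate, together with \eqref{eq:leak} for $j=l$, gives $(1-Q_\lambda)S_jQ_\lambda=O(\eps^M)$ for $\lambda\in\Lambda$. Since $F=\sum_{\lambda\in\Lambda} Q_\lambda FQ_\lambda$, identity \eqref{eq:leak} and the second estimate give
\begin{equation}\label{eq:small}
\tr\big(F(S_0^*S_1-1)\big)=\tr\big(F(b_0^*b_1-1)\big)+O(\eps^{2M})=O(\eps^{2M}).
\end{equation}
By \eqref{eq:variation}, $\int w\,y^v_k\,dt=0$ for $k<M$ and all $w\in\Sch_{\kappa_M}$. By Lemma~\ref{lem:expansion}(iii), the Fourier transform of $y^v_k$ is supported in $(-\kappa_M,\kappa_M)$. Hence $y_k^v\equiv0$. As $M$ is arbitrary, $F$ is silent. By Lemma~\ref{lem:causality}, this contradicts observability. Therefore $P=Q\in\CC$.

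\emph{Step 3: all unitary operators of $P\HH$.} Now let $\mathcal K=P\HH$ and $\mathcal B=P\CC P$. This is a compact semigroup, because $P\in\CC$. Its unitary elements form a group $\mathcal G$. Let $F$ be a self-adjoint operator of $P\HH$, commuting with $\Gamma$, such that $\tr(FX)=0$ on the corresponding space $\g$.

Take $v\in\Sch_{\kappa_M}$ and an \emph{arbitrary} $w\in\Sch$ in Step~1, and set $b_j=PS_jP$. By Lemma~\ref{lem:expansion}(ii) and Step~1, $(1-P)S_jP=O(\eps^M)$. So $b_j^*b_j=1+O(\eps^{2M})$ by \eqref{eq:leak}, and Lemma~\ref{lem:amplify} applies. As before we get \eqref{eq:small}, and then $y^v_k\equiv0$ for $k<M$. Hence $F$ is silent, and $F=0$.

It follows that $\g$ consists of all the skew-adjoint operators of $P\HH$ that commute with $\Gamma$. So every unitary operator $\Upsilon_P$ of $P\HH$ commuting with $\Gamma$ equals $PcP$ for some $c\in\CC$.

\emph{Step 4: conclusion.} The functional $c\mapsto\operatorname{Re}\tr(\Upsilon_P^*PcP)$ is real-linear and weakly continuous, and its supremum on $\CC$ is $\tr P$. It has the same supremum on the operators $\Pi S_u\Pi$ that generate $\CC$. Since, in the Hilbert--Schmidt norm,
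\[
\|S_uP-\Upsilon_PP\|_{\rm HS}^2=2\tr P-2\operatorname{Re}\tr(\Upsilon_P^*PS_uP),
\]
there are $\eta$-admissible controls with $S_uP$ arbitrarily close to $\Upsilon_PP$.

Let $\Upsilon$, $\psi_j$ and $\delta$ be as in Definition~\ref{def:contr}. Write $\Upsilon=e^{iA}$, with $A$ bounded, self-adjoint and commuting with $\Gamma$. Then $e^{iPAP}\to\Upsilon$ strongly as $P$ increases to the identity of $\Hb$. So some $\eta$-admissible $u$ satisfies $\|S_u\psi_j-\Upsilon\psi_j\|<\delta$ for all $j$. Finally, $e^{itH_0}U_u(t,-t)e^{itH_0}\to S_u$ strongly as $t\to+\infty$. Applying \eqref{eq:rec} to $\psi_j$ and to $\Upsilon\psi_j$, we obtain
\[
\lim_{n\to\infty}\|U_u(t_n,-t_n)\psi_j-\Upsilon\psi_j\|=\|S_u\psi_j-\Upsilon\psi_j\|<\delta .\qedhere
\]
\end{proof}

\begin{remark}
If $\dim\HH=n<\infty$ and $\Gamma$ is trivial, observability means that the ideal generated by $iH_m$ in $\mathrm{Lie}(iH_0,\dots,iH_m)$ is $u(n)$; see \cite{DAlessandro} for observability in finite dimension. This holds for the four-level example in \cite[Section~3]{LPLSKB}, after adding the identity to $H_2$, which only changes the global phase. That example is uncontrollable for every constant value of $u_1$. So quasi-static fields cannot be replaced by static ones in Theorem~\ref{thm:main}.
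\end{remark}

\section{Application: Atoms and molecules in a uniform electric field}\label{s-mol}

Consider $N\ge2$ particles in $\R^3$, with masses $\mu_j\in(0,\infty)$ and charges $q_j\neq0$. We assume that
\begin{itemize}
\item[\textbf{(C)}] charges of both signs are present, and particles with equal masses have equal charges.
\end{itemize}
This holds for every atom, ion or molecule made of electrons and nuclei. It excludes systems such as the positronium molecule, where charge conjugation combined with space inversion is an additional symmetry.

In a uniform field the center of mass separates. The internal configuration space is
\[
X=\Big\{x\in(\R^3)^N\ \Big|\ \sum_j\mu_jx_j=0\Big\},\qquad |x|^2=\sum_j\mu_j|x_j|^2 ,
\]
and gradients on $X$ refer to this Euclidean structure. On $\HH=L^2(X)$ we set
\[
H_0=K+V,\qquad K=-\tfrac12\Delta,\qquad V(x)=\sum_{j<k}\frac{q_jq_k}{|x_j-x_k|},\qquad d(x)=\sum_jq_jx_j .
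\]
The operator $H_0$ is self-adjoint on $\DD=H^2(X)$ \cite{Kato51}, and Hardy's inequality gives $\|V\psi\|\le C\|\psi\|_{H^1}$. The group $\Gamma$ consists of the permutations of identical particles, acting on $X$ and on $\HH$. In an electric field $\mathcal E(t)\in\R^3$ the state satisfies
\begin{equation}\label{eq:length}
i\dot\psi=\big(H_0-\mathcal E(t)\cdot d\big)\psi .
\end{equation}

\begin{theorem}\label{thm:molecule}
Assume \textbf{\upshape(C)}. Let $\Upsilon$ be a unitary operator of $\Hb$ commuting with $\Gamma$, let $\psi_1,\dots,\psi_k\in\Hb$, and let $\delta,\eta>0$. Then there are $\theta\in\R$ and a field $\mathcal E\in\Sch$, with $\sup|\mathcal E|<\eta$ and $\mathcal E_1,\mathcal E_2\in\Sch_\eta$, such that, for arbitrarily large $T$, the propagator of \eqref{eq:length} from $-T$ to $T$ maps each $\psi_j$ to within $\delta$ of $e^{i\theta}\Upsilon\psi_j$.
\end{theorem}

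For neutral atoms and positive atomic ions, $\Hb$ has infinite dimension by Zhislin's theorem \cite[Theorem~XIII.7]{RS}.

We first put \eqref{eq:length} in the form \eqref{system}. Let $\gamma_j=q_j/\mu_j$ and $\bar\gamma=\sum q_j/\sum\mu_j$. For $a\in\R^3$, the gradient of $a\cdot d$ is the constant vector $\zeta(a)=((\gamma_j-\bar\gamma)a)_j\in X$. If $\dot u=\mathcal E$ and $\dot\vartheta=\frac12|\zeta(u)|^2$, the change of gauge
\begin{equation}\label{eq:gauge}
\psi(t)=e^{iu(t)\cdot d-i\vartheta(t)}\,\tilde\psi(t)
\end{equation}
turns \eqref{eq:length} into \eqref{system} for $\tilde\psi$, with $m=3$ and $a\cdot H=-i\,\zeta(a)\cdot\nabla$. As usual, this defines the propagator of \eqref{eq:length}. The operators $H_1,H_2,H_3$ are of first order, so \textbf{(A)} holds. It remains to prove observability.

\begin{prop}\label{prop:obs}
Assume \textbf{\upshape(C)}. Let $F$ be a self-adjoint finite-rank operator with range in $H^2(X)$, commuting with $\Gamma$. If $F$ satisfies \eqref{eq:unobs} for every piecewise constant control, then $F=0$.
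\end{prop}

The proof uses strong fields, which displace particles with different ratios $\gamma_j$ relative to each other. Let $\mathcal A$ be the set of pairs $\{j,k\}$ with $\gamma_j\ne\gamma_k$. By \textbf{(C)}, it is the edge set of a connected complete multipartite graph on $\{1,\dots,N\}$. For $\alpha=\{j,k\}\in\mathcal A$ and real $f\in C_c^\infty(\R^3)$, set
\[
z_\alpha(x)=\frac{x_j-x_k}{\gamma_j-\gamma_k},\qquad c_\alpha=\frac{q_jq_k}{|\gamma_j-\gamma_k|},\qquad W_f=\sum_{\alpha\in\mathcal A}c_\alpha\,f\circ z_\alpha .
\]
The linear map $z=(z_\alpha):X\to(\R^3)^{\mathcal A}$ is injective. The Cartesian components satisfy $\nabla z_\alpha^p\cdot\nabla z_\beta^{p'}=G_{\alpha\beta}\delta_{pp'}$, where $G_{\alpha\beta}=0$ for disjoint edges and
\begin{equation}\label{eq:gram}
G_{\{j,k\}\{j,k\}}=\frac{\mu_j^{-1}+\mu_k^{-1}}{(\gamma_j-\gamma_k)^2},\qquad
G_{\{j,k\}\{j,l\}}=\frac{\mu_j^{-1}}{(\gamma_j-\gamma_k)(\gamma_j-\gamma_l)}\quad(k\ne l).
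\end{equation}

Let $\mathcal V$ be the smallest real vector space that contains every $W_f$ and is closed under the product $(\varphi,\varphi')\mapsto\nabla\varphi\cdot\nabla\varphi'$. Its elements are $\Gamma$-invariant, smooth, and bounded with all their derivatives. The next two lemmas show that $\mathcal V$ is as large as this symmetry allows. The first one uses Whitney's argument for recovering a graph from the adjacency of its edges \cite{Whitney}.

\begin{lemma}\label{lem:graph}
Let $\pi$ be a permutation of $\mathcal A$ such that $c_{\pi\beta}G_{\pi\alpha\,\pi\beta}=c_\beta G_{\alpha\beta}$ for all $\alpha,\beta$. Then $\pi$ is induced by an element of $\Gamma$.
\end{lemma}

\begin{proof}
Since $G$ is symmetric, $c_\alpha/c_{\pi\alpha}$ takes the same value on adjacent edges, and hence on all edges. So $\pi$ multiplies $G$ by a constant, which equals $1$, as one sees by taking traces. Therefore $\pi$ preserves the adjacency of edges and the linear relations among the $z_\alpha$.

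If the graph is a star, then $\pi$ permutes its leaves. These have a common value of $\gamma$, so the first formula in \eqref{eq:gram} shows that masses are preserved. We conclude by \textbf{(C)}.

Otherwise the graph remains connected after removing any vertex. So every vertex has degree at least two, and any two edges lie on a common cycle. A family of pairwise adjacent edges is a triangle or has a common vertex, and the corresponding $z_\alpha$ are linearly independent exactly in the second case. The maximal independent families of this kind are thus the sets of all edges through a vertex. They are permuted by $\pi$, so there is a permutation $\sigma$ of the vertices with $\pi\{j,k\}=\{\sigma j,\sigma k\}$.

Up to a factor, the only linear relation among the edges of a cycle $(j_1,\dots,j_n)$ is $\sum_s(\gamma_{j_s}-\gamma_{j_{s+1}})z_{\{j_s,j_{s+1}\}}=0$. Hence the ratio $(\gamma_{\sigma j}-\gamma_{\sigma k})/(\gamma_j-\gamma_k)$ is constant along every cycle, and therefore on $\mathcal A$. Its value is $\pm1$, because $\max|\gamma_j-\gamma_k|$ is unchanged by $\sigma$. The second formula in \eqref{eq:gram} now gives $\mu_{\sigma j}=\mu_j$ for all $j$, and $\sigma\in\Gamma$ by \textbf{(C)}.
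\end{proof}

\begin{lemma}\label{lem:density}
If $\rho\in L^1(X)$ is $\Gamma$-invariant and $\int\rho\,\varphi=0$ for all $\varphi\in\mathcal V$, then $\rho=0$.
\end{lemma}

\begin{proof}
For $x^0$ in an open set of full measure, the points $z_\alpha(x^0)$ are pairwise distinct. It suffices to show that $\rho$ vanishes near such an $x^0$. Choose open balls $B_\alpha\subset\R^3$ centered at these points, with disjoint closures, and let $B=\prod_\alpha B_\alpha$. For each permutation $\pi$ of $\mathcal A$, set
\[
O_\pi=\{x\in X\mid z_{\pi\alpha}(x)\in B_\alpha\text{ for all }\alpha\},\qquad O=O_{\rm id}\ni x^0 .
\]
These open sets are bounded and pairwise disjoint. If $f$ vanishes on all the balls except $B_\alpha$, then $W_f=c_{\pi\alpha}f\circ z_{\pi\alpha}$ on $O_\pi$.

We first construct elements of $\mathcal V$ with small support. Order the edges as $\alpha_1,\dots,\alpha_n$, each one after the first being adjacent to an earlier one. Given $f_\alpha\in C_c^\infty(B_\alpha)$, define
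\[
\varphi_1=W_{f_{\alpha_1}},\qquad \varphi_s=\nabla W_{f_{\alpha_s}}\cdot\nabla\varphi_{s-1},\quad 2\le s\le n .
\]
At a point $x$ of the support of $\varphi_n$, each of the $n$ disjoint balls contains one of the $n$ points $z_\beta(x)$. So $\varphi_n$ has compact support in $\bigcup_\pi O_\pi$. On $O$ it equals $\big(D_0(\bigotimes_\alpha f_\alpha)\big)\circ z$, where
\[
D_0=\prod_\alpha c_\alpha\ \prod_{s=2}^n\Big(\sum_{r<s}G_{\alpha_s\alpha_r}\nabla_{\alpha_s}\cdot\nabla_{\alpha_r}\Big)
\]
is a nonzero differential operator with constant coefficients on $(\R^3)^{\mathcal A}$.

Next we remove the unwanted parts of the support. Let $\pi$ not be induced by $\Gamma$. By Lemma~\ref{lem:graph} there are $\alpha,\beta$ with $c_{\pi\beta}G_{\pi\alpha\,\pi\beta}\ne c_\beta G_{\alpha\beta}$. Let $L_\alpha$ and $L'_\alpha$ be functions $W_f$, with $f$ vanishing on the other balls and equal on $B_\alpha$ to the first coordinate and to half its square, respectively. Define $L_\beta$ in the same way. The function
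\[
\theta_\pi=\nabla L'_\alpha\cdot\nabla L_\beta-c_{\pi\beta}G_{\pi\alpha\,\pi\beta}\,L_\alpha\ \in\mathcal V
\]
vanishes on $O_\pi$, and on $O$ it is a nonzero multiple of $z^1_\alpha$. Apply the operators $\nabla\theta_\pi\cdot\nabla$ to $\varphi_n$, successively for all such $\pi$. We obtain $\Phi[f]\in\mathcal V$, with compact support in $\Gamma O$, such that
\[
\Phi[f]=\Big(D\big(\textstyle\bigotimes_\alpha f_\alpha\big)\Big)\circ z\quad\text{on }O .
\]
Here $D$ is again a nonzero operator with constant coefficients, independent of $f=(f_\alpha)$.

The distribution $\dive(\rho\nabla\Phi[f])$ is $\Gamma$-invariant, has compact support in $\Gamma O$, and annihilates $\mathcal V$. Let $\omega$ be its part supported in $O$. Testing against $\Phi[f']$, for another family $f'$, and using $\Gamma$-invariance, we get
\[
\Big\langle z_*\omega,\,D\big(\textstyle\bigotimes_\alpha f'_\alpha\big)\Big\rangle=0 .
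\]
Tensor products span a dense subspace of $C_c^\infty(B)$. So the distribution $z_*\omega$, which has compact support in $B$, is annihilated by the transpose of $D$. Taking Fourier transforms gives $z_*\omega=0$, and $\omega=0$ because $z$ is injective.

Thus $\dive(\rho\nabla\varphi)=0$ for all $\varphi=(Dh)\circ z$ with $h\in C_c^\infty(B)$. A nonzero operator with constant coefficients is surjective on polynomials, so $\varphi$ can be made equal to any polynomial near $x^0$. Linear $\varphi$ show that $\rho$ is constant near $x^0$, and $\varphi=|x|^2$ shows that the constant is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obs}]
We use Trotter's formula, and the fact that convergence of self-adjoint operators on a common core implies strong convergence of their unitary groups \cite[Theorems VIII.21, VIII.25 and VIII.30]{RS}.

\emph{Step 1: translations.} Let $\psi\in H^2(X)$, $u\in\R^3$, $t\ge0$, and set $\psi_t=e^{-itH(u)}\psi$ and $\psi^0_t=e^{-it(K+u\cdot H)}\psi$. The second evolution preserves the $H^1$ norm and the expectation of $u\cdot H$. Duhamel's formula and Hardy's inequality give
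\[
\|\psi_t-\psi^0_t\|\le Ct\|\psi\|_{H^1},
\]
with $C$ independent of $u$. By conservation of $\langle\psi_t,H(u)\psi_t\rangle$ and the analogue of \eqref{eq:output} for $u\cdot H$,
\[
\langle\psi_t,H_0\psi_t\rangle-\langle\psi,H_0\psi\rangle\le Ct|u|\,\|\psi\|_{H^1}\big(\|\psi_t\|_{H^1}+\|\psi\|_{H^1}\big).
\]
Hence $\|\psi_t\|_{H^1}\le C(1+t|u|)\|\psi\|_{H^1}$.

As $t\to0^+$, the operators $e^{-itH(a/t)}$ are therefore uniformly bounded on $H^1$, and they converge strongly in $L^2$ to the translation $\tau_a=e^{-ia\cdot H}$. By \eqref{eq:output}, identity \eqref{eq:unobs} extends to the semigroup $\mathcal U_0$ generated by $e^{-itH_0}$, $t\ge0$, and $\tau_a$, $a\in\R^3$. This semigroup preserves $H^2(X)$.

Let $\mathcal T$ be the complex span, closed in trace norm, of the operators $UFU^*$ with $U\in\mathcal U_0$. Its elements commute with $\Gamma$. Let $\mathcal U\supset\mathcal U_0$ be the set of unitary operators $U$ with $U\mathcal TU^*\subset\mathcal T$. It is a strongly closed subsemigroup of the unitary group.

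\emph{Step 2: the potentials $W_f$.} Passing to the Kramers--Henneberger frame \cite{Henneberger}, we have $\tau_a^*H_0\tau_a=K+V_a$, where
\[
V_a(x)=V(x+\zeta(a))=V^\flat(x)+V^\sharp_a(x),\qquad V_a^\sharp=\sum_{\alpha\in\mathcal A}\frac{c_\alpha}{|z_\alpha+a|},
\]
and $V^\flat$ does not depend on $a$. For $\psi\in H^2(X)$,
\[
\frac{\partial}{\partial a_3}\langle\tau_a\psi,H_0\tau_a\psi\rangle
=-\frac{d}{dt}\Big|_{t=0}\langle e^{-itH_0}\tau_a\psi,H_3\,e^{-itH_0}\tau_a\psi\rangle ,
\]
since both sides equal $2\operatorname{Re}\langle-iH_3\tau_a\psi,H_0\tau_a\psi\rangle$. Thus, for $F'=UFU^*$ with $U\in\mathcal U_0$, the function $\tr(V_a^\sharp F')$ does not depend on $a_3$. It tends to zero as $|a|\to\infty$, by Hardy's inequality and the density of $C_c^\infty$ in $H^1$. So it vanishes identically. Now
\[
W_f=\int V^\sharp_a\,d\nu(a),\qquad d\nu(a)=-\frac1{4\pi}(\Delta f)(-a)\,da .
\]
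Hence $\tr(W_fF')=0$, and this extends to all $F'\in\mathcal T$ because $W_f$ is bounded.

Let $f\neq0$. The measure $\nu$ has total mass zero, so $\nu=c(\nu_1-\nu_0)$, with $c>0$ and compactly supported probability measures $\nu_0,\nu_1$. The operators $K+V_a$ and their averages in $a$ are self-adjoint on $H^2(X)$, and $a\mapsto V_a\psi$ is continuous in $L^2$ for $\psi\in H^2(X)$. Approximate $(1-s)\nu_0+s\nu_1$ by finitely supported probability measures and apply Trotter's formula. With $K_0=K+\int V_a\,d\nu_0(a)$, this gives
\[
e^{-it(K_0+sW_f/c)}\in\mathcal U,\qquad t\ge0,\quad 0\le s\le1 .
\]
Since $W_f$ is bounded, the conjugate of any $F'\in\mathcal T$ by this operator is real-analytic in $s\in\R$ for the trace norm. It therefore stays in $\mathcal T$ for all real $s$. Letting $t\to0^+$ with $ts$ fixed, we obtain $e^{isW_f}\in\mathcal U$ for all $s\in\R$.

\emph{Step 3: all symmetric potentials.} Consider the real vector space of smooth real functions $\varphi$, bounded with all their derivatives, such that
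\begin{equation}\label{eq:good}
e^{is\varphi}\in\mathcal U\ \text{ for all }s\in\R,\qquad \tr(\varphi F')=0\ \text{ for all }F'\in\mathcal T .
\end{equation}
We claim that it contains $|\nabla\varphi|^2$ whenever it contains $\varphi$. As in \cite{DN}, the identity
\[
e^{-i\varphi/\sqrt t}\,(tH_0)\,e^{i\varphi/\sqrt t}=tH_0-i\sqrt t\,\big(\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi\big)+\tfrac12|\nabla\varphi|^2\quad\text{on }H^2(X)
\]
shows that $e^{-i\varphi/\sqrt t}e^{-itH_0}e^{i\varphi/\sqrt t}\to e^{-i|\nabla\varphi|^2/2}$ strongly as $t\to0^+$. Rescaling $\varphi$, we get $e^{-is|\nabla\varphi|^2}\in\mathcal U$ for $s\ge0$, and then for all real $s$ by analyticity.

Next let $F'=UFU^*=\sum_r f_r|\psi_r\rangle\langle\psi_r|$, with $U\in\mathcal U_0$. Apply the second property in \eqref{eq:good} to the conjugate of $F'$ by $e^{-itH_0}e^{is\varphi}$, and differentiate at $t=0$. We find, for all $s$,
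\[
\sum_rf_r\int_X\Big(\nabla\varphi\cdot\operatorname{Im}(\bar\psi_r\nabla\psi_r)+s\,|\nabla\varphi|^2|\psi_r|^2\Big)=0 .
\]
So $\tr(|\nabla\varphi|^2F')=0$, and the claim follows.

By polarization and Step~2, \eqref{eq:good} holds for all $\varphi\in\mathcal V$. For bounded $\varphi$, its first property is equivalent to $[\varphi,\mathcal T]\subset\mathcal T$. This in turn means that $\tr(\varphi[F',Y])=0$ for all $F'\in\mathcal T$ and all bounded operators $Y$ annihilating $\mathcal T$. Both properties in \eqref{eq:good} are therefore weak-$*$ closed in $L^\infty(X)$. By Lemma~\ref{lem:density}, they hold for every bounded real $\Gamma$-invariant $\varphi$.

We draw three consequences. The position density of every $F'\in\mathcal T$ vanishes, since it is $\Gamma$-invariant. By dominated convergence, $e^{i\varphi}\in\mathcal U$ for every real measurable $\Gamma$-invariant $\varphi$. In particular $e^{itV}\in\mathcal U$, and Trotter's formula gives $e^{-iK}\in\mathcal U$.

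\emph{Step 4: the kernel of $F$.} Let $A_1,A_2\subset X$ be disjoint, bounded, measurable and $\Gamma$-invariant. Conjugate $F$ by $\exp(is_1\mathbf 1_{A_1}+is_2\mathbf 1_{A_2})$ and extract the Fourier coefficient of $e^{i(s_1-s_2)}$. This gives $\mathbf 1_{A_1}F\mathbf 1_{A_2}\in\mathcal T$. The operator $e^{-iK}e^{-i|x|^2/2}\in\mathcal U$ is the Fourier transform followed by multiplication by a function of modulus one. So the momentum density of $\mathbf 1_{A_1}F\mathbf 1_{A_2}$ vanishes as well. In terms of the integral kernel of $F$,
\[
\int_{A_1}\int_{A_2}F(x,x')\,e^{-i\xi\cdot(x-x')}\,dx'\,dx=0,\qquad\xi\in X .
\]
Take for $A_1$ and $A_2$ the $\Gamma$-orbits of small balls centered at $x$ and $x'$. Lebesgue's differentiation theorem gives, for almost every $(x,x')$,
\[
\sum_{\sigma,\sigma'\in\Gamma}F(\sigma x,\sigma'x')\,e^{-i\xi\cdot(\sigma x-\sigma'x')}=0,\qquad \xi\in X.
\]
For almost every $(x,x')$, the points $\sigma x-\sigma'x'$ are pairwise distinct, so the exponentials are linearly independent. Hence $F=0$.
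\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:molecule}]
By Proposition~\ref{prop:obs}, System~\eqref{system} is observable. Let $u$ be given by Theorem~\ref{thm:main}, with accuracy $\delta/2$, and set $\mathcal E=\dot u$. This field has the required size and frequencies. As $T\to\infty$, the factors $e^{iu(\pm T)\cdot d}$ in \eqref{eq:gauge} tend strongly to the identity, and $\vartheta(T)-\vartheta(-T)$ converges. The conclusion follows with $\theta=-\frac12\int|\zeta(u(t))|^2dt$.
\end{proof}

\section{Application: Enantio-selective excitation of a chiral molecule}\label{s-enantio}

The two enantiomers of a chiral molecule are exchanged by the inversion $(I\psi)(x)=\psi(-x)$, which commutes with $H_0$ and $\Gamma$. They have the same energies, so one cannot select either of them by its transition frequencies. Selective excitation by electric fields has been established for rigid rotors in \cite{Leibscher2022} and for a three-level model in \cite[Section~5]{LPLSKB}. We can now dispense with these reductions.

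Call \emph{symmetry sector} the range in $\Hb$ of a minimal orthogonal projection of the group algebra of $\Gamma$. Choosing a sector amounts to fixing the permutation symmetry of the spin states of the electrons and nuclei, on which the field does not act.

\begin{corollary}\label{cor:enantio}
Assume \textbf{\upshape(C)}, and let $(\psi_1,\dots,\psi_k)$ and $(\chi_1,\dots,\chi_k)$ be orthonormal families in one symmetry sector. Then a single field as in Theorem~\ref{thm:molecule} steers every $\psi_j$ arbitrarily close to $\chi_j$, up to a common phase.

In particular, let $\psi_L$ and $\psi_R=I\psi_L$ be orthogonal unit vectors in a symmetry sector, and let $\chi\perp\psi_R$ be a unit vector in the same sector. Then $\psi_L$ can be steered to $\chi$ while $\psi_R$ returns to itself, with arbitrary precision and up to a common phase.
\end{corollary}

\begin{proof}
The isotypic component of $\Hb$ containing the sector is the tensor product of an irreducible representation of $\Gamma$ with that sector. So every unitary operator of the sector extends to a unitary operator of $\Hb$ commuting with $\Gamma$. Choose one that maps each $\psi_j$ to $\chi_j$, and apply Theorem~\ref{thm:molecule}.
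\end{proof}

The corollary requires the enantiomeric states to be bound states. It does not apply to isomers that exist only as long-lived resonances above a dissociation threshold.

\section{Conclusion}

For bilinear quantum systems with Kato-small couplings, observability implies approximate controllability on the bound states, whatever the rest of the spectrum. Weak controls suffice, and only one of them has to oscillate rapidly. The many-body Coulomb Hamiltonian in a uniform electric field is observable, so the permutation symmetry of identical particles is the only restriction on the control of bound states of atoms and molecules. We have not treated scattering states or models with clamped nuclei, and the dependence of the control time on the accuracy remains to be determined.

\end{document}
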